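\documentclass[12pt]{article}
\usepackage[width=16cm,height=22cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\KK}{\mathbb K}
\newcommand{\HH}{\mathbb H}
\newcommand{\Ex}{\mathbf E}
\newcommand{\Pb}{\mathbf P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

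\title{Metallic surfaces and metallic transitions of disordered topological insulators in hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the surface spectrum of a disordered topological insulator on a hyperbolic half-space of dimension at least three fills the bulk gap and is purely absolutely continuous, however strong the disorder at the surface. This includes the three-dimensional $\ZZ_2$ insulator. We also prove that in the bulk, for every non-elementary hyperbolic group, a strong topological invariant can change only across absolutely continuous spectrum.
\end{abstract}

\section*{Introduction}

Let $\Gamma$ be a non-elementary Gromov hyperbolic group acting freely, with finitely many orbits, on a connected, locally finite graph $X$. The main example is a crystal in hyperbolic space $\HH^d$. There $\Gamma$ is a torsion-free cocompact group of isometries, the vertices of $X$ are orbitals placed equivariantly in $\HH^d$, and the Gromov boundary $\partial X$ is the sphere $S^{d-1}$. Let $\KK$ be $\CC$, $\RR$ or the quaternions $\mathbf H$, corresponding to the symmetry classes A, AI and AII. On $\ell^2(X,\KK)$ we consider the Anderson Hamiltonian
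\begin{equation}\label{eq:H}
(H\psi)(x)=\sum_y h(x,y)\psi(y)+\lambda\omega_x\psi(x),\qquad \lambda>0.
\end{equation}
The $\omega_x$ are bounded i.i.d.\ real random variables with a bounded density. The hopping term $h(x,y)=\overline{h(y,x)}\in\KK$ vanishes unless $x$ and $y$ are equal or adjacent. It is \emph{connected}, meaning that its non-zero entries link any two sites. It is also \emph{periodic}, meaning that $h(\gamma x,\gamma y)=u_\gamma(x)h(x,y)\overline{u_\gamma(y)}$ for some gauge factors $u_\gamma(x)$ of modulus one. Magnetic fields are thus allowed.

If $E$ lies in a spectral gap, the Fermi projection $P_E=1_{(-\infty,E]}(H)$ has a class in the $K$-theory of the Roe algebra of $X$. Pairing it with a \emph{symbol} $F$ on $\partial X$ gives an invariant $\ind_F(P_E)$ with values in $\ZZ$ or $\ZZ_2$, see \S\ref{sec:symbols}. For instance, if $d=3$, $\KK=\mathbf H$, and $F(\xi)$ is right multiplication by $\xi_1\mathbf i+\xi_2\mathbf j+\xi_3\mathbf k$, then
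\[
\ind_F(P_E)=\dim_\RR\ker\big(P_EFP_E|_{\ran P_E}\big)\bmod 2
\]
is the hyperbolic version of the strong invariant of Fu, Kane and Mele \cite{FKM}.

For a crystal in $\HH^d$, take a hyperplane on which a subgroup $\Gamma'\subset\Gamma$ acts cocompactly, preserving both sides. Let $W$ be the set of sites on one side, and let $Y\subset W$ be the layer of sites within some fixed distance of the hyperplane. A \emph{half-space Hamiltonian} $H_W$ is an operator on $\ell^2(W,\KK)$ whose matrix elements agree with those of $H$, except between sites of $Y$. On $Y$ the hopping may be changed in any way that leaves it of finite range, connected and $\Gamma'$-periodic on $W$. The potentials on $Y$ may be replaced by any bounded independent random variables with bounded densities and $\Gamma'$-invariant laws.

\begin{theorem}\label{thm:surface}
Let $d\ge3$. Let $I$ be an open interval in the almost sure resolvent set of $H$, and suppose that $\ind_F(P_E)\neq0$ for $E\in I$ and some symbol $F$. Then, almost surely, $I\subset\spec(H_W)$ and the spectrum of $H_W$ in $I$ is purely absolutely continuous.
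\end{theorem}

The disorder at the surface may be arbitrarily strong. The second theorem concerns the bulk, and holds for every $\Gamma$ as above.

\begin{theorem}\label{thm:bulk}
Let $H^t$, $t\in[0,1]$, be Hamiltonians of the form \eqref{eq:H} with common gauge factors, whose hopping terms and disorder strengths depend continuously on $t$. Let $I$ be an open interval. Suppose that, for a dense set of $t$, the operator $H^t$ almost surely has no absolutely continuous spectrum in $I$. Then for every symbol $F$, every $t$ and every $E\in I$, the index $\ind_F(P^t_E)$ is almost surely well defined. It is non-random, and it depends neither on $t$ nor on $E$.
\end{theorem}

No spectral gap or localization estimate is assumed here. It follows that a band with non-zero index contains absolutely continuous spectrum, and that a topological insulator passes through a metallic phase when the disorder is increased (Corollary \ref{cor:metal}). This applies, for example, to the $\ZZ_2$ invariant of quantum spin Hall models on hyperbolic lattices \cite{Urwyler}.

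\medskip

Ludewig and Thiang \cite{LT} proved that a coarse index forces the gaps of the Landau Hamiltonian to fill up on a hyperbolic half-plane, and noted that their method extends to higher dimensions. Gap filling by itself leaves open whether the new states conduct, since disorder also fills gaps with localized states. For one-dimensional edges in the Euclidean plane, absolutely continuous spectrum is known in great generality \cite{BW,BC,DSZ,BY}. These proofs use the fact that an edge can be cut at a single point. For surfaces of higher dimension, index theory excludes localization in the sense of Aizenman and Molchanov \cite{PSB}, but this does not determine the spectral type. Physicists expect the disordered surface of a three-dimensional $\ZZ_2$ insulator to be metallic at all energies in the gap \cite{Bardarson,NKR}. Theorem \ref{thm:surface} proves the spectral form of this prediction in hyperbolic space.

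In the Euclidean bulk, a jump of the Chern number produces at least one dynamically delocalized energy \cite{BES,GKS,PRR}, which is compatible with pure point spectrum. Absolutely continuous spectrum for i.i.d.\ potentials has been obtained on trees \cite{Klein,AW}, on the hyperbolic square lattice \cite{BO}, and, in a recent preprint, on $\ZZ^d$ with $d\geq 3$ \cite{OAI}. Those results need weak disorder or a quantitative lower bound on the Green function. Here a topological invariant takes their place.

Theorem \ref{thm:bulk} is a quantum analogue of the intermediate phase of percolation in the hyperbolic plane, found by Benjamini and Schramm \cite{BS}. Our use of mass transport, and of the fact that a measure on a hyperbolic space has few branch points, is modelled on Hutchcroft's work on percolation \cite{Hutchcroft}. The one-site arguments descend from Simon and Wolff \cite{SW} and from Jak\v si\'c and Last \cite{JL1,JL2}.

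\medskip

\noindent{\bf Outline.} In \S\ref{sec:index} we set up the index pairings and show that the bulk index vanishes if the surface resolvent asymptotically commutes with functions at infinity. In \S\ref{sec:singular} we show that singular spectrum in hyperbolic geometry comes from eigenfunctions with a sizeable weight on single sites, uniformly in the energy. In \S\ref{sec:proofs} we deduce that such states move slower than ballistically, and prove both theorems. The letters $C,c$ denote positive constants that may change from line to line.

\section{Index pairings at infinity}\label{sec:index}

\subsection{Symbols and their index}\label{sec:symbols}

Write $\overline X=X\cup\partial X$. Fix $J_1,\dots,J_k\in M_n(\KK)$ with $J_i^*=-J_i$ and $J_iJ_j+J_jJ_i=-2\delta_{ij}$. Let $\mathcal F$ be the compact manifold of all $F\in M_n(\KK)$ with
\[
F^*=-F,\qquad F^2=-1,\qquad FJ_i=-J_iF\quad(1\le i\le k).
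\]
A \emph{symbol} on a compact space is a continuous map to $\mathcal F$. Since $\mathcal F$ is a neighbourhood retract and $X$ is discrete, symbols on $\partial X$ and their homotopies extend to $\overline X$.

We regard $\ell^2(X,\KK^n)$ as a complex Hilbert space if $\KK=\CC$, and as a real one otherwise. Operators such as $H$ act componentwise from the left. Matrices act from the right, so constant matrices commute with $H$.

Consider the Grothendieck group of finite-dimensional modules for $k$ Clifford generators, modulo the modules that admit a further generator. This quotient is $\ZZ$, $\ZZ_2$ or $0$. If $T$ is a skew-adjoint Fredholm operator anticommuting with the $J_i$, let $\ind T$ be the class of $\ker T$ in it. By Atiyah and Singer \cite{AS}, $\ind T$ is locally constant in the operator norm. In particular, compact perturbations do not change it.

Call a $\KK$-linear projection $P$ on $\ell^2(X,\KK)$ \emph{admissible} if $[P,f]$ is compact for every real $f\in C(\overline X)$. For such $P$, a symbol $F$ on $\overline X$ and any constant $F_*\in\mathcal F$, set
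\[
\ind_F(P)=\ind\big(PFP+(1-P)F_*\big).
\]
This depends only on the homotopy class of $F|_{\partial X}$, and only on $P$ modulo compact operators. Bounded operators of finite range have compact commutators with $C(\overline X)$, and so do their norm limits. Hence $P_E$ is admissible when $E$ lies in a gap. Its index is then non-random by Kolmogorov's zero--one law, because changing one $\omega_x$ changes $P_E$ by a compact operator.

The proof of the next lemma uses the algebra of a pair of projections from \cite{ASS}.

\begin{lemma}\label{lem:stable}
For each admissible $P$ there is $\delta>0$ such that $\ind_F(P')=\ind_F(P)$ for all admissible $P'$ with $\|[P-P',F]\|<\delta$.
\end{lemma}

\begin{proof}
Put $K=P-FPF^{-1}$ and $S=1-P-FPF^{-1}$. Both commute with the $J_i$, and
\[
FK=-KF,\qquad FS=SF,\qquad SK=-KS,\qquad S^2=1-K^2 .
\]
The operator $K=[P,F]F^{-1}$ is compact, and $\ker(K-1)$ is the kernel of $PFP$ on $\ran P$. The skew-adjoint operator $FS$ commutes with $K$, anticommutes with the $J_i$, and has square $K^2-1$. It therefore provides a further Clifford generator on each eigenspace of $K$ with eigenvalue in $(0,1)$. Thus $\ind_F(P)$ is the class of $\ran 1_{(s,1]}(K)$ for any $s\in(0,1)$. If $s\notin\spec(K)$, the isomorphism class of this module is stable under small changes of $K$.
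\end{proof}

\begin{remark}
On $S^{d-1}$, the symbols $F(\xi)=\sum_j\xi_je_j$ built from Clifford generators $e_j$ give the strong invariants of the periodic table; see \cite{GSB} for the Euclidean case.

Non-zero values occur in hyperbolic space. If $\HH^d/\Gamma$ is spin, the coarse index of the Dirac operator generates the $K$-theory of the Roe algebra over the coefficient ring, and it is detected on the sphere at infinity \cite{HR}. It comes from an equivariant index. Every strong invariant is therefore attained by a projection $p$ over the reduced group $C^*$-algebra with coefficients in $\KK$. A connected finite-range approximation of $1-2p$ is a hopping term with this invariant, which persists for small $\lambda$. In dimension three every orientable $\HH^3/\Gamma$ is spin. Cocompact groups with a cocompact hyperplane exist in every dimension \cite{Millson}.
\end{remark}

\subsection{Commutators and the first moment}

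Let $Y\subset X$ consist of finitely many orbits of a subgroup $\Gamma'\subset\Gamma$, with set of representatives $O$. We allow $Y=X$ and $\Gamma'=\Gamma$. Let $T$ be a random operator on $\ell^2(Y)$ such that $\Ex\|T(x,y)\|^2$ is invariant under the diagonal action of $\Gamma'$. Define
\[
\tn T^2=\sum_{o\in O}\sum_{y\in Y}\dist(o,y)\,\Ex\|T(y,o)\|^2,
\]
where $\dist$ is the graph metric of $X$. By invariance, $\tn{T^*}=\tn T$.

\begin{lemma}\label{lem:comm}
Let $f\in C(\overline X)$. If $T$ is bounded and $\tn T<\infty$, then $[T,f]$ is almost surely compact. If $\|T_j\|\le C$ and $\tn{T_j}\to0$, then $\|[T_j,f]\|\to0$ in probability.
\end{lemma}

\begin{proof}
Let $A,B\subset Y$ have disjoint closures in $\overline X$. By hyperbolicity, all geodesics from $A$ to $B$ meet a fixed ball. If $\gamma y\in A$ and $\gamma o\in B$, the image of this ball under $\gamma^{-1}$ thus meets a given geodesic from $o$ to $y$. This happens for at most $C\dist(o,y)$ elements $\gamma$. Hence
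\begin{equation}\label{eq:cross}
\Ex\|1_AT1_B\|_{\rm HS}^2\le C_{A,B}\tn T^2 .
\end{equation}
We may take $f$ real. For $\eps>0$, put $A_j=\{j\eps\le f<(j+1)\eps\}$ and $f'=\sum_j j\eps1_{A_j}$. Then
\[
[T,f]=[T,f-f']+\eps\sum_{i,j}(j-i)1_{A_i}T1_{A_j}.
\]
The first term and the terms with $|i-j|=1$ have total norm at most $4\eps\|T\|$. Estimate \eqref{eq:cross} applies to each of the finitely many remaining terms. Both claims follow on letting $\eps\to0$.
\end{proof}

\subsection{An obstruction at the surface}

Now let $W$, $Y$ and $H_W$ be as in the Introduction. We enlarge $Y$ so that it contains all sites of $W$ adjacent to $X\setminus W$. If $\iota:\ell^2(W)\to\ell^2(X)$ is the inclusion, then
\begin{equation}\label{eq:B}
B:=H\iota-\iota H_W\quad\text{has finite range and satisfies}\quad B=B1_Y .
\end{equation}
The limit points of $W$ form a closed disc $D\subset S^{d-1}$, and those of $Y$ form its rim $\partial D$. Write $\overline W=W\cup D$ and $G_W(z)=(H_W-z)^{-1}$. The following statement concerns a single realization of the disorder.

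\begin{proposition}\label{prop:obstruction}
Let $E\notin\spec(H)$, and suppose that $E$ is not an eigenvalue of $H_W$. Suppose that, along some sequence $\eta\downarrow0$,
\[
\big\|[\eta1_YG_W(E+i\eta)1_Y,\,f]\big\|\to0\qquad\text{for all }f\in C(\overline W).
\]
Then $\ind_F(P_E)=0$ for every symbol $F$.
\end{proposition}

\begin{proof}
\emph{Step 1.} By \eqref{eq:B}, we have $\iota G_W(z)=(H-z)^{-1}(\iota+BG_W(z))$. Put $R=\iota^*(H-E)^{-1}B$. Using this identity at $z=E+i\eta$, and its adjoint at $\bar z$, we get
\[
\eta G_W(E+i\eta)=R\,\big(\eta1_YG_W(E+i\eta)1_Y\big)R^*+o(1)
\]
in norm. The operator $R$ is a norm limit of finite-range operators, so $[R,f]$ is compact. If $f$ vanishes on $\partial D$, then $f1_Y$ is compact too. Since $E$ is not an eigenvalue, $\eta G_W$ and its adjoint tend to zero strongly, so their products with compact operators tend to zero in norm. Hence, for $a(s)=(s-i)^{-1}$ and $a_\eta=a((H_W-E)/\eta)$,
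\begin{equation}\label{eq:asym}
\|[a_\eta,f]\|\to0\ \text{ for all }f,\qquad \|a_\eta f\|\to0\ \text{ if }f|_{\partial D}=0 .
\end{equation}
The functions $a$ satisfying \eqref{eq:asym} form a closed $*$-subalgebra, so \eqref{eq:asym} holds for all $a\in C_0(\RR)$.

\emph{Step 2.} Choose a continuous $g:\RR\to[0,1]$ equal to $1$ on $(-\infty,-1]$ and to $0$ on $[1,\infty)$. Put $Q_\eta=g((H_W-E)/\eta)$, with $\eta$ so small that $g((H-E)/\eta)=P_E$. Let $f\in C(\overline W)$ vanish on $\partial D$. For continuous $\varphi$, the operator $f(\varphi(H_W)-\iota^*\varphi(H)\iota)$ is compact, as one checks on polynomials. In particular $f(Q_\eta-Q_\eta^2)$ is compact. So $Q_\eta$ and $C(\overline W)$ define a homomorphism from $C(Z)$ to the Calkin algebra, where
\[
Z=([0,1]\times\partial D)\cup(\{0,1\}\times D).
\]
Each symbol $\sigma$ on $Z$ thus gives a Fredholm operator modulo compact operators. Its index $\ind\sigma$ is a homotopy invariant of $\sigma$.

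After a homotopy, $F$ equals a constant $F_*$ on the closure of $S^{d-1}\setminus D$. Modulo compact operators, $P_EFP_E+(1-P_E)F_*$ is then the direct sum of $F_*+Q_\eta(F-F_*)$ on $W$ and $F_*$ on $X\setminus W$. Hence $\ind_F(P_E)=\ind\sigma_0$, where $\sigma_0$ equals $F$ on $\{1\}\times D$ and $F_*$ elsewh|ere on $Z$.

Contracting $D$ to a point of its rim gives a homotopy $F_t$ of symbols on $D$ from $F$ to $F_*$. Define $\sigma_t(s,\xi)=F_{st}(\xi)$ if $s=1$ or $\xi\in\partial D$, and $\sigma_t(0,\xi)=F_*$. This is a homotopy from $\sigma_0$ to a symbol $\sigma_1$ that equals $F_*$ on $\{0,1\}\times D$.

\emph{Step 3.} Approximate $\sigma_1-F_*$ on $Z$, to within $\frac12$, by a finite sum $\sum_j b_j(s)f_j(\xi)$. Here the $b_j$ are real and vanish at $0$ and $1$. The $f_j$ are continuous on $\overline W$, skew-adjoint, and anticommute with the $J_i$. Then
\[
T_\eta=F_*+\tfrac12\sum_j\big(b_j(Q_\eta)f_j+f_jb_j(Q_\eta)\big)
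\]
is Fredholm with index $\ind\sigma_1$. We have $b\circ g\in C_0(\RR)$ whenever $b(0)=b(1)=0$. By \eqref{eq:asym}, the assignment $b\otimes f\mapsto(b(Q_\eta)f)_\eta$ therefore defines a homomorphism from $C_0((0,1)\times\partial D)$ to the algebra of bounded sequences of operators modulo null sequences. The class of $(T_\eta)_\eta$ is the image of a matrix function within $\frac12$ of the unitary $\sigma_1$. So it is invertible, $T_\eta$ is invertible for small $\eta$ in the sequence, and $\ind\sigma_1=0$.
\end{proof}

\section{Singular spectrum in hyperbolic geometry}\label{sec:singular}

To treat the bulk and the surface together, we use the following setting in this section. A non-elementary hyperbolic group $\Gamma$ acts freely on a connected graph $\cX$ of bounded degree. The operator $H$ has a bounded, connected, periodic hopping term $h$. Its potentials $v_x$ are independent and uniformly bounded, with $\Gamma$-invariant laws and uniformly bounded densities. The set $Y\subset\cX$ consists of finitely many orbits, with representatives $O$. Finally, $I$ is a bounded open interval such that almost surely
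\begin{equation}\label{eq:layer}
\|1_Y\psi\|\ge c\|\psi\|\qquad\text{for all }\psi\in\ran 1_I(H).
\end{equation}

\subsection{Varying the potential at one site}

We view $H$ as a complex-linear operator on $\ell^2(\cX,\CC^r)$, with $r=2$ if $\KK=\mathbf H$ and $r=1$ otherwise. Let $\delta_x$ be the inclusion of $\CC^r$ at $x$, and put $T(x,y)=\delta_x^*T\delta_y$. Norms are operator norms.

For real $\varphi$, the entry $\varphi(H)(x,y)$ lies in $\KK$, so it is a multiple of a unitary. The diagonal entry is a real scalar $\int\varphi\,d\mu_x$, where $\mu_x$ is a probability measure. Write $G=(H-z)^{-1}$ with $z=E+i\eta$ and $\eta>0$. Then $G(x,x)$ is a scalar, $G\delta_x$ is a multiple of an isometry, and
\[
\eta\|G\delta_x\|^2=\im G(x,x).
\]

Let $G^{(y)}$ be the resolvent of $H$ with the site $y$ removed, extended by zero. The Schur complement formula gives
\begin{equation}\label{eq:schur}
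G(y,y)=\frac1{v_y-\Sigma_y},\qquad G\delta_y=g_yG(y,y),\qquad \delta_y^*G=G(y,y)b_y,\qquad G=G^{(y)}+g_yG(y,y)b_y,
\end{equation}
where $\Sigma_y$, $g_y$, $b_y$ and $G^{(y)}$ do not depend on $v_y$. Since $\int\im G(y,y)\,dv_y=\pi$, we have the spectral averaging bound \cite{SW}
\begin{equation}\label{eq:avg}
\Ex\,\mu_y(N)\le C\,\Ex|N|\qquad\text{for random Borel sets $N$ not depending on }v_y .
\end{equation}

\begin{lemma}\label{lem:onestep}
For all $x\ne y$, $S\subset\cX$ and $\eps>0$,
\[
\Pb\big(\|1_SG\delta_x\|<\eps\|1_SG\delta_y\,G(y,x)\|\big)\le C\eps .
\]
\end{lemma}

\begin{proof}
Fix all potentials except $v_y$. Put $\tau=v_y-\Sigma_y$ and $\Xi=1_Sg_yb_y\delta_x$; we may assume $\Xi\ne0$. By \eqref{eq:schur},
\[
1_SG\delta_x=1_SG^{(y)}\delta_x+\Xi/\tau,\qquad 1_SG\delta_y\,G(y,x)=\Xi/\tau^2 .
\]
Apply a norming functional of $\Xi$ to the first expression. The event in question then implies $|\tau||1+\alpha\tau|<\eps$, for some $\alpha\in\CC$ not depending on $v_y$. If $|\alpha\tau|\le\frac12$, this gives $|\tau|<2\eps$. Otherwise it gives $|\tau+1/\alpha|<2\eps$. So $v_y$ lies in a fixed set of measure at most $8\eps$.
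\end{proof}

We will combine this with the identity
\begin{equation}\label{eq:conn}
[1_Z,H]=(H-z)\,[G,1_Z]\,(H-z),\qquad Z\subset\cX ,
\end{equation}
each matrix element of which involves only finitely many entries of $G$.

Let $\cS$ be the set of energies $E$ such that almost surely $\im G(x,x;E+i0)=0$ for all $x$. Call $E$ \emph{localized} if almost surely $\sup_{\eta>0}\|G(E+i\eta)\delta_x\|<\infty$ for all $x$. The next lemma is a version of the zero--one laws in \cite{JL1,AW}.

\begin{lemma}\label{lem:01}
For almost every $E$, the following hold. If $\im G(x,x;E+i0)=0$ with positive probability for some $x$, then $E\in\cS$. If $\sup_\eta\|G\delta_x\|<\infty$ with positive probability for some $x$, then $E$ is localized.
\end{lemma}

\begin{proof}
For almost every $E$, all entries of $G(E+i0)$ almost surely exist and are finite. Let $Z$ be the random set of sites with the property under consideration. If $x\in Z$ and $y\notin Z$, then $\|G\delta_x\|/\|G\delta_y\|\to0$ as $\eta\downarrow0$. Also $\|G\delta_y\,G(y,x)\|=\|G\delta_y\|\|G(y,x)\|$. Lemma \ref{lem:onestep} with $S=\cX$ therefore shows that almost surely $G(y,x;E+i0)=0$ for all such pairs.

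For $x\in Z$ we have $\im G(x,x;E+i0)=0$. Since $\im G\geq0$, it follows that $G(x,y;E+i0)=G(y,x;E+i0)^*=0$ as well. By \eqref{eq:conn}, $1_Z$ commutes with $H$. As $h$ is connected, $Z$ is empty or all of $\cX$. Ergodicity finishes the proof.
\end{proof}

\subsection{Green functions spread in every direction}

Choose representatives for all orbits in $\cX$, including those in $O$. Write $p(x)=\gamma$ if $x$ is the image under $\gamma$ of a representative. For $A\subset\overline\Gamma=\Gamma\cup\partial\Gamma$, let $1_A$ denote the indicator of $p^{-1}(A)$. Fix open sets $A_1,A_2,A_3\subset\overline\Gamma$ that meet $\partial\Gamma$ and have pairwise disjoint closures.

We use two standard facts \cite{Tukia}. First, every sequence of distinct elements of $\Gamma$ has a subsequence converging to a constant $\xi^+\in\partial\Gamma$, locally uniformly on the complement in $\overline\Gamma$ of one point $\xi^-$. Second, the pairs of fixed points of loxodromic elements are dense in $\partial\Gamma\times\partial\Gamma$.

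\begin{lemma}\label{lem:branch}
If $m$ is a probability measure on $\Gamma$ and $\kappa>0$, then at most $C\kappa^{-3}$ elements $\gamma$ satisfy $m(\gamma A_i)\ge\kappa$ for all $i=1,2,3$.
\end{lemma}

\begin{proof}
The set $\Gamma_*$ of all $\gamma$ with $\gamma A_i\cap A_i\ne\emptyset$ for $i=1,2,3$ is finite. Otherwise, take a sequence in it with limit points $\xi^\pm$ as above. Two of the closures $\overline{A_i}$ miss $\xi^-$, and both would have to contain $\xi^+$. It follows that a triple of points lies in $\gamma A_1\times\gamma A_2\times\gamma A_3$ for at most $|\Gamma_*|$ elements $\gamma$. Therefore $\sum_\gamma\prod_im(\gamma A_i)\le|\Gamma_*|$.
\end{proof}

For $x\in Y$, let $\cT_x(z,\kappa)$ be the event that
\[
\|1_{p(x)A_i}G(z)\delta_x\|\ge\kappa\|G(z)\delta_x\|\qquad\text{for }i=1,2,3.
\]
By \eqref{eq:schur}, it does not depend on $v_x$.

\begin{lemma}\label{lem:spread}
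There are a constant $C_0$ and a bounded function $e(z)$, with $e(E+i\eta)\to0$ as $\eta\downarrow0$ for $E\in\cS$, such that the following holds. For $n\ge1$, $\kappa_n=2^{-C_0n^2}$, $o\in O$, $E\in I$ and $\eta\le1$,
\[
\Pb\big(\cT_o(z,\kappa_n)\text{ fails}\big)\le Cn\big(2^{-n}+e(z)\big).
\]
\end{lemma}

\begin{proof}
Write $\Phi_x(S)=\|1_SG\delta_x\|$. We first compare the two ends of an edge $xy$ with $h(x,y)\ne0$. Let $U$ be the set of sites within distance one of $x$ or $y$, and let $c_0\in(0,1)$ be small. Suppose that
\begin{equation}\label{eq:imsmall}
\im G(u,u)\le c_0/2\qquad\text{for all }u\in U .
\end{equation}
Then $\|(\im G)(u,u')\|\le c_0/2$ for $u,u'\in U$. Join $u$ and $u'$ if $\|(\re G)(u,u')\|\ge c_0$. This entry is a multiple of a unitary. So for joined sites, all singular values of $G(u,u')$ and of $G(u',u)$ are at least $c_0/2$.

Let $Z\subset U$ be the component of $x$ for this relation. If $y\notin Z$, the $(x,y)$ entry of \eqref{eq:conn} gives $|h(x,y)|\le Cc_0$, which is false for small $c_0$. Hence $y\in Z$. Apply Lemma \ref{lem:onestep} to all pairs in $U$. For $0<\eps\le\frac12$ and any fixed $S$, we obtain
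\begin{equation}\label{eq:edge}
\eps^{L}\Phi_y(S)\le\Phi_x(S)\le\eps^{-L}\Phi_y(S)
\end{equation}
with a constant $L$, outside an event of probability $C\eps+\Pb(\eqref{eq:imsmall}\text{ fails})$. We will use only finitely many orbits of edges. Let $e(z)$ be the largest probability that \eqref{eq:imsmall} fails for one of them.

We now treat $A=A_1$; the other two sets are handled in the same way. Suitable powers of loxodromic elements give $s,t\in\Gamma$ mapping $\overline\Gamma\setminus A$ into $A_2$ and $A_3$ respectively. The $2^n$ words $\gamma$ of length $n$ in $s$ and $t$ map $\overline\Gamma\setminus A$ to pairwise disjoint sets. So any two of the sets $\gamma A$ cover $\overline\Gamma$, and the events $\{\Phi_o(\gamma A)<\frac12\Phi_o(\cX)\}$ are pairwise disjoint. Choose a word $\gamma$ whose event has probability at most $2^{-n}$.

The sites $o$ and $\gamma o$ are linked by $n$ translates of two fixed paths with non-zero hopping. Apply \eqref{eq:edge} along this path, with $\eps=2^{-n}$, to both $S=p^{-1}(\gamma A)$ and $S=\cX$. Outside an event of probability $Cn(2^{-n}+e(z))$, we get
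\[
\Phi_{\gamma o}(\gamma A)\ge2^{-Cn^2}\Phi_o(\gamma A)\ge2^{-Cn^2-1}\Phi_o(\cX)\ge2^{-2Cn^2-1}\Phi_{\gamma o}(\cX).
\]
Translating by $\gamma^{-1}$ proves the lemma.
\end{proof}

\subsection{Singular spectrum has heavy atoms}

Put $w_x(E)=\mu_x(\{E\})$. We use the \emph{mass transport principle}: if $t(x,y)\ge0$ is a random function on $Y\times Y$ whose expectation is $\Gamma$-invariant, then
\[
\sum_{o\in O}\sum_{y\in Y}\Ex\,t(o,y)=\sum_{o\in O}\sum_{x\in Y}\Ex\,t(x,o).
\]

\begin{proposition}\label{prop:heavy}
There is a function $\phi(\delta)=\exp(-c\sqrt{\log(1/\delta)})$ such that, for all Borel sets $J\subset I\cap\cS$, all $o\in O$ and all $0<\delta<1$,
\[
\Ex\,\mu_o\big(\{E\in J: w_o(E)<\delta\}\big)\le C\phi(\delta)\,|J| .
\]
\end{proposition}

\begin{proof}
Almost surely, all $\mu_x$ are singular on $J$. Choose a finite measure $\mu$ dominating every $\mu_x$, and put $\rho_x=d\mu_x/d\mu$. By \eqref{eq:layer}, for Borel $N\subset I$,
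\[
\sum_{y\in Y}\mu_y(N)\ge c_1\operatorname{rank}1_N(H)
\]
with $c_1>0$. So $\sum_{y\in Y}w_y(E)\ge c_1$ at eigenvalues. Away from eigenvalues, $\sum_{y\in Y}\rho_y=\infty$ holds $\mu_o$-almost everywhere on $I$, since a non-zero spectral projection of finite rank contains an eigenvector. For $R>0$ and $x\in Y$, define
\[
\rho_{x,R}=\sum_{y\in Y,\ \dist(x,y)\le R}\rho_y,\qquad
D_x=\{E\in J:\ 0<c_1\rho_x<\delta\rho_{x,R}\}.
\]
As $R\to\infty$, the set $D_o$ increases to a set containing $\mu_o$-almost all $E\in J$ with $w_o(E)<\delta$. It thus suffices to bound $\Ex\mu_o(D_o)$ uniformly in $R$.

Fix $n$, and let $N_x$ be the set of $E$ for which $\cT_x(E+i\eta,\kappa_n)$ holds. By \eqref{eq:avg} and Lemma \ref{lem:spread},
\begin{equation}\label{eq:notT}
\limsup_{\eta\downarrow0}\Ex\,\mu_o(J\setminus N_o)\le Cn2^{-n}|J| .
\end{equation}
Apply mass transport to
\[
t(x,y)=1_{\{\dist(x,y)\le R\}}\int_{D_x\cap N_x}\frac{\rho_x\rho_y}{\rho_{x,R}}\,d\mu ,
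\]
which does not depend on the choice of $\mu$. This gives
\begin{equation}\label{eq:mt}
\sum_{o\in O}\Ex\,\mu_o(D_o\cap N_o)\le\frac{\delta}{c_1}\sum_{o\in O}\Ex\int_J\#\{x\in Y:\dist(o,x)\le R,\ E\in D_x\cap N_x\}\,d\mu_o(E).
\end{equation}

We now bound the count as $\eta\downarrow0$. For $\mu_o$-almost every $E\in J$ with $\rho_x(E)>0$, we have $\im G(x,x)\to\infty$, because $\mu_x$ is singular on $J$. On the other hand, $\im G^{(o)}(x,x)$ stays bounded outside a Lebesgue null set that does not depend on $v_o$. By \eqref{eq:avg}, this set is almost surely $\mu_o$-null. So $\|G^{(o)}\delta_x\|/\|G\delta_x\|\to0$, while by \eqref{eq:schur}
\[
G\delta_x=g_o\,G(o,x)+G^{(o)}\delta_x .
\]
Recall that $g_o$ is a multiple of an isometry. For small $\eta$, every $x$ counted in \eqref{eq:mt} therefore satisfies $\|1_{p(x)A_i}g_o\|\ge\frac12\kappa_n\|g_o\|$ for $i=1,2,3$. Apply Lemma \ref{lem:branch} to the probability measure $m(A)=\|1_Ag_o\|_{\rm HS}^2/\|g_o\|_{\rm HS}^2$. It shows that the count is eventually at most $C\kappa_n^{-6}$, whatever the value of $R$.

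The count is also bounded by a constant depending on $R$, so Fatou's lemma applies. With \eqref{eq:avg}, \eqref{eq:notT} and \eqref{eq:mt}, it yields
\[
\Ex\,\mu_o(D_o)\le C\big(n2^{-n}+\delta\,2^{6C_0n^2}\big)|J| .
\]
Take for $n$ the integer part of $\sqrt{\log_2(1/\delta)/(12C_0)}$. If this is zero, the claim follows from \eqref{eq:avg}.
\end{proof}

\begin{corollary}\label{cor:dichotomy}
Either $I$ contains a localized energy, or almost surely $I\subset\spec(H)$ and the spectrum in $I$ is purely absolutely continuous.
\end{corollary}

\begin{proof}
The spectrum is non-random by ergodicity, and energies outside it are localized. So suppose that $I$ carries singular spectrum with positive probability. By \eqref{eq:layer} and periodicity, the same is true of $\mu_o$ for some $o\in O$.

The singular part of $\mu_o$ is carried by the energies at which $\im G(o,o)\to\infty$. At these energies $\im\Sigma_o(E+i0)=0$, a condition that does not involve $v_o$. By Lemma \ref{lem:01}, it almost surely fails for almost every $E\notin\cS$. Hence \eqref{eq:avg} shows that the singular part of $\mu_o$ is almost surely carried by $\cS$. By Proposition \ref{prop:heavy}, it is atomic on $I$.

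At an atom, $\|g_o\|^2=\|G\delta_o\|^2/|G(o,o)|^2\to1/w_o(E)$. So by \eqref{eq:avg}, the set of $E\in I$ at which $\|g_o\|$ stays bounded has positive expected Lebesgue measure. Since $G(o,o;E+i0)$ is finite almost everywhere, $\|G\delta_o\|$ stays bounded at almost all of these energies. Lemma \ref{lem:01} now gives a localized energy in $I$.
\end{proof}

\section{Topology forces absolutely continuous spectrum}\label{sec:proofs}

Fix a site $o$ and put $\ell(x)=\dist(o,x)$, using the metric of $X$. For bounded $f$ with $f(o)=0$,
\begin{equation}\label{eq:lip}
fG\delta_o=G\,[H,f]\,G\delta_o .
\end{equation}
Applied to truncations of $\ell$, this gives the ballistic bound
\begin{equation}\label{eq:ballistic}
\eta\|\ell G\delta_o\|\le C\|G\delta_o\| .
\end{equation}
Both statements also hold for $H_W$. By \eqref{eq:avg}, $\eta\,\Ex\|G\delta_o\|^2\le C$, so the quantity $\tn{\eta G}$ is always bounded in the bulk. Each theorem comes down to showing that this bound can be improved in the presence of singular spectrum.

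\subsection{Metallic surfaces}

\begin{proof}[Proof of Theorem \ref{thm:surface}]
We apply \S\ref{sec:singular} to $H_W$, with the group $\Gamma'$. This group is non-elementary hyperbolic because $d\ge3$. Let $I'$ be an open interval with compact closure in $I$, let $E\in I'$, and let $\psi\in\ran1_{I'}(H_W)$. By \eqref{eq:B},
\[
\iota\psi=(H-E)^{-1}\big(\iota(H_W-E)\psi+B1_Y\psi\big).
\]
So \eqref{eq:layer} holds if $I'$ is short enough, and countably many such intervals cover $I$. If the theorem fails, Corollary \ref{cor:dichotomy} provides a localized energy $E\in I$ for $H_W$.

Write $G=G_W(E+i\eta)$. For $o\in O$, put
\[
q_\eta=\eta\,\|\ell^{1/2}G\delta_o\|^2/\|G\delta_o\|^2 .
\]
By \eqref{eq:schur}, $q_\eta$ does not depend on $v_o$. Integrating over $v_o$ first, we get
\[
\eta^2\,\Ex\|\ell^{1/2}G\delta_o\|^2=\Ex\big[q_\eta\im G(o,o)\big]\le C\,\Ex q_\eta .
\]
By \eqref{eq:ballistic}, for every $R\ge0$,
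\[
q_\eta\le\eta R+C\,\|1_{\{\ell>R\}}G\delta_o\|/\|G\delta_o\| .
\]
In particular, $q_\eta$ is bounded. Since $E$ is localized, $G\delta_o$ almost surely converges in norm to a non-zero limit as $\eta\downarrow0$. Hence $q_\eta\to0$ almost surely, and so $\tn{\eta1_YG1_Y}\to0$.

By Lemma \ref{lem:comm} and separability of $C(\overline X)$, there is a sequence $\eta\downarrow0$ along which the commutator hypothesis of Proposition \ref{prop:obstruction} holds almost surely. A localized energy is almost surely not an eigenvalue. Therefore $\ind_F(P_E)=0$, a contradiction.
\end{proof}

\subsection{Metallic transitions}

Now take $\cX=Y=X$ in \S\ref{sec:singular}, so that \eqref{eq:layer} is automatic. This time we need a rate that is uniform in the energy.

\begin{proposition}\label{prop:slow}
Suppose that $H$ almost surely has no absolutely continuous spectrum in a bounded open interval $I$. Then, for $E_0$ in a compact subset of $I$ and $0<\eta\le1$,
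\begin{equation}\label{eq:slow}
\tn{G(E_0+i\eta)}\le C\eta^{-1}\exp\big(-c\,|\log\eta|^{1/4}\big).
\end{equation}
In a family $H^t$ as in Theorem \ref{thm:bulk}, the constants can be chosen independent of $t$.
\end{proposition}

\begin{proof}
Almost every energy in $I$ lies in $\cS$. By Proposition \ref{prop:heavy} and \eqref{eq:avg}, the expected restriction of $\mu_o$ to $\{w_o<\delta\}$ has density at most $C\phi(\delta)$ on $I$.

We note that eigenvalues almost surely have multiplicity at most $r$. Indeed, suppose that $w_x(E)>0$ and that the multiplicity exceeds $r$. Then some eigenvector vanishes at $x$, so $E$ is an eigenvalue of the operator with $x$ removed. These eigenvalues form a countable set not depending on $v_x$, which is almost surely $\mu_x$-null by \eqref{eq:avg}. Consequently $\sum_yw_y(E)\le1$ for all $E$.

Let $z=E_0+i\eta$ and $\delta_1,\delta_2\in(0,1)$. Define the random sets
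\[
\Lambda=\{E\in I:w_o(E)\ge\delta_1\},\qquad
S=\{y\in X:w_y(E)\ge\delta_2\text{ for some }E\in\Lambda\}.
\]
Then $|\Lambda|\le1/\delta_1$ and $|S|\le1/(\delta_1\delta_2)$. We claim that $G\delta_o$ is concentrated on $S$. First,
\[
\eta\,\Ex\|1_{\RR\setminus\Lambda}(H)G\delta_o\|^2\le C\big(\eta+\phi(\delta_1)\big).
\]
Next, $\|1_{\{E\}}(H)(y,o)\|^2\le w_y(E)w_o(E)$. By the Cauchy--Schwarz inequality,
\[
\|1_{X\setminus S}1_\Lambda(H)G\delta_o\|^2\le\frac1{\delta_1}\sum_y\ \sum_{E\in I,\ w_y(E)<\delta_2}\frac{w_o(E)w_y(E)}{|E-z|^2}.
\]
Take expectations, sum over $o\in O$, and exchange $o$ and $y$ by mass transport. Since $\sum_yw_y\le1$, the result is at most $C\phi(\delta_2)/(\delta_1\eta)$. Thus
\begin{equation}\label{eq:lumps}
\eta\,\Ex\|1_{X\setminus S}G\delta_o\|^2\le C\big(\eta+\phi(\delta_1)+\phi(\delta_2)/\delta_1\big).
\end{equation}

We now flatten the distance function near $S$. Let $f(x)$ be the number of integers $0\le j<\ell(x)$ such that neither $j$ nor $j+1$ belongs to $\ell(S)$. Then $f(o)=0$ and $\ell\le f+2|S|$. The function $f$ is $1$-Lipschitz, and it is constant across every edge that meets $S$. So \eqref{eq:lip}, applied to truncations of $f$, gives
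\[
\eta\|fG\delta_o\|\le C\|1_{X\setminus S}G\delta_o\| .
\]
Together with \eqref{eq:lumps} and $\eta\,\Ex\|G\delta_o\|^2\le C$, this yields
\[
\eta^3\,\Ex\|\ell G\delta_o\|^2\le C\big(\eta+\phi(\delta_1)+\phi(\delta_2)/\delta_1+\eta^2(\delta_1\delta_2)^{-2}\big).
\]
For small $\eta$, choose $\delta_2=\eta^{1/4}$ and $\delta_1=\phi(\delta_2)^{1/2}$. The right side is then at most $C\exp(-c|\log\eta|^{1/4})$. Estimate \eqref{eq:slow} follows from $\|\ell^{1/2}G\delta_o\|^2\le\|\ell G\delta_o\|\|G\delta_o\|$ and the Cauchy--Schwarz inequality.

The constants depend on $H$ only through $\|H\|$, the bound on the densities, and a lower bound for $|h|$ on the finitely many paths used in Lemma \ref{lem:spread}. The same paths and bounds serve for all nearby $t$, and $[0,1]$ is compact.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bulk}]
We may assume that $I$ is bounded. For $\eta>0$, estimate \eqref{eq:ballistic} gives $\|\ell G\delta_o\|\le C\eta^{-2}$. This has two consequences. First, $\tn G\le C\eta^{-2}$. Second, two resolvents $G,G'$ in our family with the same $\eta$ satisfy $\tn{G-G'}^2\le C\eta^{-2}\|G-G'\|$. So $G^t(E+i\eta)$ is continuous in $(t,E)$ for the seminorm $\tn\cdot$. In particular \eqref{eq:slow}, known for a dense set of $t$, holds for all $t$.

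By \eqref{eq:avg}, a fixed $E$ is almost surely not an eigenvalue. Hence, as a strong improper integral,
\begin{equation}\label{eq:fermi}
P_E^t=\frac12-\frac1\pi\int_0^\infty\re G^t(E+i\eta)\,d\eta .
\end{equation}
The bound \eqref{eq:slow} is integrable at $0$, and $\eta^{-2}$ is integrable at $\infty$. By dominated convergence, $\tn{P^t_E}$ is finite, and $P^t_E$ is continuous in $(t,E)\in[0,1]\times I$ for $\tn\cdot$. By Lemma \ref{lem:comm}, $P^t_E$ is almost surely admissible, and $[P_E^t,F]$ is norm continuous in probability. By Lemma \ref{lem:stable}, $\ind_F(P^t_E)$ is continuous in probability.

Take $t$ in the given dense set. Corollary \ref{cor:dichotomy}, applied to subintervals, shows that localized energies are dense in $I$. Let $E$ be one of them, and let $H'$ arise from $H^t$ by resampling the potential at one site $x$. The two resolvents at $E+i\eta$ differ by an operator of finite rank. Its norm is at most $C\|G\delta_x\|\|G'\delta_x\|$, which is almost surely bounded as $\eta\downarrow0$ and is $O(\eta^{-2})$ at infinity. By \eqref{eq:fermi}, the two Fermi projections differ by a compact operator, so they have the same index. Kolmogorov's zero--one law shows that $\ind_F(P_E^t)$ is non-random.

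The index takes values in a discrete group, is continuous in probability, and is non-random on a dense set of parameters. It is therefore non-random everywhere and locally constant. Since $[0,1]\times I$ is connected, it is constant.
\end{proof}

\begin{corollary}\label{cor:metal}
Let $H$ be as in \eqref{eq:H}.
\begin{enumerate}
\item If $a<b$ lie in spectral gaps of $H$ and $\ind_F(P_a)\ne\ind_F(P_b)$, then $H$ almost surely has absolutely continuous spectrum in $(a,b)$.
\item Suppose that $E$ lies in a spectral gap of the clean operator ($\lambda=0$), and that its Fermi projection has non-zero index. Then for every $\eps>0$ there is a non-empty open interval of disorder strengths $\lambda$ for which $H$ almost surely has absolutely continuous spectrum in $(E-\eps,E+\eps)$.
\end{enumerate}
\end{corollary}

\begin{proof}
By ergodicity, the presence of absolutely continuous spectrum in an interval has probability zero or one. For (1), apply Theorem \ref{thm:bulk} to the constant family, on an interval slightly larger than $[a,b]$.

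For (2), the gap and the index persist for small $\lambda$. For large $\lambda$, the spectrum is pure point at all energies by Aizenman and Molchanov \cite{AM}. (Their argument applies verbatim when $r=2$, since $G(x,x)$ is scalar.) By Theorem \ref{thm:bulk}, the index at $E$ then equals the index below the spectrum, which is zero. Now apply Theorem \ref{thm:bulk} to the family joining a small and a large value of $\lambda$.
\end{proof}

\begin{remark}
Hyperbolicity is used in the crossing estimate \eqref{eq:cross} and in Lemmas \ref{lem:branch} and \ref{lem:spread}. The argument does not apply to Euclidean lattices, and the Euclidean version of Theorem \ref{thm:surface} is not addressed here. Nor do we treat continuum operators, singular distributions of the potential, or the symmetry classes with chiral or particle--hole symmetry. In each of these cases the one-site analysis of \S\ref{sec:singular} would need a replacement.
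\end{remark}

\end{document}
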